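\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\DeclareMathOperator{\cav}{cav}
\DeclareMathOperator{\vex}{vex}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\dist}{dist}
\newcommand{\R}{\mathbb{R}}

\begin{document}
\title{Two-sided signaling in zero-sum games is undecidable;\\
and cheap talk cannot even be approximated}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that when each player of a zero-sum game has an informed signaler on her side, it is undecidable whether the value is nonnegative. Equivalently, this question is undecidable for the Mertens--Zamir value of a repeated game with incomplete information on both sides. The result holds for games of a fixed size, in which one signaler knows a single bit.

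We also study a signaler who is free to lie and faces a listener who knows it, in the long cheap talk model of Aumann and Hart. For every $\epsilon>0$, no algorithm distinguishes games in which some equilibrium pays the signaler at least $1-\epsilon$ from games in which every equilibrium pays him at most $\epsilon$.
\end{abstract}

\section{Introduction}

Someone who knows more than the players of a game can steer the game by choosing what to tell them. Dughmi \cite{Dug} proposed \textsc{Zero-Sum Signaling} as a basic computational version of this problem. Alice and Bob play a zero-sum game with a random payoff matrix. Sam sees the matrix, commits to a public signaling scheme, and tries to maximize the value for Alice. Cheng et al.\ \cite{CCD} gave a quasi-polynomial additive approximation scheme, and Rubinstein \cite{Rub} proved a nearly matching lower bound under the exponential time hypothesis. Rubinstein also showed that approximation becomes NP-hard if Sam may secretly depart from the scheme that he announced.

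In all of these results Sam is the only source of information, and the players believe him. We drop each assumption in turn, using in each case a standard model from game theory. In both cases the problem becomes undecidable. We begin by giving Bob a signaler of his own.

\begin{defn}[\textsc{Two-Sided Signaling} \cite{Lar,KLRT}]\label{def:two}
The input consists of finite type sets $K,L$, rational priors $p\in\Delta(K)$ and $q\in\Delta(L)$, and rational payoff matrices $G^{kl}$. Nature draws $k\sim p$ and $l\sim q$ independently. Sam and Sue take turns, with no deadline. On his turn Sam commits to a signaling scheme for $k$, and its signal is made public; Sue does the same for $l$. The public beliefs converge, and Alice and Bob play the zero-sum game given by the expected matrix under the limit beliefs. Sam maximizes Alice's expected payoff and Sue minimizes it. We write $v(p,q)$ for the value of their contest.
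\end{defn}

The number $v(p,q)$ is a classical object. It is also the limit value of the repeated zero-sum game in which Alice knows $k$ and Bob knows $l$, characterized by Mertens and Zamir in 1971 \cite{MZ71}. If Sue has only one type, it is the optimum of \textsc{Zero-Sum Signaling}, and also the Aumann--Maschler value \cite{AM}. That optimum is definable in the first-order theory of the reals, so comparing it with a rational number is decidable. Giving Sue one bit changes this.

\begin{thm}[Main Result]\label{thm:two}
It is undecidable whether an instance of \textsc{Two-Sided Signaling} has $v(p,q)\ge 0$. This holds even if Sue has two types, Alice has eight actions, and the numbers of Sam's types and Bob's actions are bounded by an absolute constant.
\end{thm}

Theorem \ref{thm:two} is necessarily about the exact value. The values of the finitely repeated games converge to $v$ at an explicit rate \cite{MSZ}, so $v$ can be approximated to any additive accuracy. For a dishonest signaler, even approximation is impossible.

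\subsection{The computational complexity of cheap talk}

Consider a financial adviser who is paid on commission. His client knows this, so she discounts any advice that he would give whatever the facts were. He can still inform her, but only through statements that he has no incentive to falsify.

In Rubinstein's \textsc{Zero-Sum Lying} the players do not reason in this way: they trust the announced scheme. Rubinstein points out this weakness, and suggests studying Sam's incentives and longer interactions. The standard way to do so is to let Sam say whatever he likes and to require an equilibrium.

\begin{defn}[\textsc{Cheap-Talk Signaling} \cite{AH03}]
Sam privately observes a type $k\sim p$ from a finite set. In each round $t=1,2,\dots$, Sam and Alice simultaneously send each other a bit. Messages are free, and neither party can commit to anything. After the talk, Alice chooses one of finitely many actions. Each party's payoff depends only on $k$ and on that action. The input is the prior and the two payoff tables, all rational. The goal is to find Sam's largest expected payoff in a Nash equilibrium.
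\end{defn}

\begin{thm}\label{thm:talk}
For every rational $\epsilon\in(0,1/2)$, no algorithm distinguishes between the following two cases for an instance of \textsc{Cheap-Talk Signaling} with Sam's payoffs in $[0,1]$:
\begin{itemize}
\item some equilibrium gives Sam expected payoff at least $1-\epsilon$;
\item every equilibrium gives Sam expected payoff at most $\epsilon$.
\end{itemize}
This holds even if the numbers of types and actions are bounded by an absolute constant.
\end{thm}

\subsubsection*{Further discussion of cheap talk}

\begin{itemize}
\item Here Sam has payoffs of his own, whereas in \cite{Rub} he shares Alice's. On the other hand, Bob is not needed at all.
\item If Sam can commit, or if a trusted mediator is available, the same input defines a linear program. With a single message from Sam and a constant number of types, the problem is also solvable in polynomial time \cite{BTXZ}.
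\item The talk has no deadline, but it need not be long. The good equilibria that we construct finish with probability one, after a constant expected number of steps.
\item The theorem concerns exact equilibria. We make no claim about approximate incentive constraints.
\end{itemize}

\subsection{Related work}

Mertens and Zamir \cite{MZ81} showed that the value of a two-sided repeated game can be transcendental. Laraki \cite{Lar} introduced the game of competing belief splittings, and Koessler et al.\ \cite{KLRT} developed it as a model of information design.

Cheap talk goes back to Crawford and Sobel \cite{CS}. Forges \cite{For} showed that additional rounds can create new equilibrium payoffs. Aumann and Hart \cite{AH03}, building on \cite{Hart,AH86}, characterized all equilibrium payoffs by martingales. The closest hardness result is due to Babichenko et al.\ \cite{BTXZ}: with one message, approximating Sam's best equilibrium to within some constant is NP-hard.

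We are not aware of an earlier undecidability result for either model. Our starting point, probabilistic automata, was used by Madani, Hanks and Condon \cite{MHC} to prove undecidability for partially observable Markov decision processes. The idea of a belief that travels around an endless loop, stopping with constant probability on each pass, comes from the examples in \cite{AH86}.

\subsection{Techniques}

We reduce from the following problem. Given two stochastic matrices and an initial vector, do all products of the matrices keep the vector inside a given half-space? The public belief about Sam's type will store the current vector.

\paragraph{The challenge}
In a Markov decision process, the transitions of the hidden state apply the matrices for us. In signaling the hidden state never changes, and beliefs form a martingale. No one can move a belief from $x$ to $Mx$.

Sam can, however, split a belief. Store vectors in several blocks of coordinates, and let $e(x)$ and $e'(x)$ denote $x$ written in two different blocks. Then
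\[
e(x)=\tfrac12\,e'(Mx)+\tfrac12\,\bigl(2e(x)-e'(Mx)\bigr).
\]
Half of the time this signal performs one step of the computation. Otherwise it leads to a \emph{remainder}, where the computation stops. The remainders form a polytope, so a finite game can recognize them. By allowing only these remainders, we leave Sam no other way to move between the blocks.

It remains to force Sam to keep taking steps. For this we use a one-dimensional \emph{clock} that swings back and forth. In Theorem \ref{thm:two} the clock is the belief about Sue's bit. In Theorem \ref{thm:talk} it is the payoff promised to one of Sam's types.

A failure late in the computation has tiny probability, so these ideas alone give no gap. For Theorem \ref{thm:talk} we add a special type of Sam, whose incentive constraints turn any failure, however unlikely, into a collapse of the whole conversation.

\section{Preliminaries}

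We write $\Delta_d$ for the probability simplex in $\R^d$ and $t_+=\max\{t,0\}$. Distances are in $\ell_1$, and the distance to the empty set is $1$.

\subsubsection*{Probabilistic automata}

An \emph{automaton} consists of rational column-stochastic $d\times d$ matrices $M_-,M_+$ and rational vectors $x_0\in\Delta_d$ and $f\in\R^d$. Put
\[
C=\{x\in\Delta_d: f\cdot x\ge0\}.
\]
A vector $x$ is \emph{safe} if $Mx\in C$ for every product $M$ of the two matrices, including the empty product.

\begin{thm}[\cite{Paz}; fixed dimension by \cite{BC}]\label{thm:pfa}
For some fixed $d$, it is undecidable whether $x_0$ is safe.
\end{thm}

This is the emptiness problem with a strict cutpoint $\lambda$: take $f$ to be $\lambda\mathbf 1$ minus the indicator of the accepting states. We may assume that $x_0\in C$. We may also assume the following.

\begin{lem}\label{lem:reset}
Theorem \ref{thm:pfa} remains true under the promise that either $x_0$ is safe or no vector is safe.
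\end{lem}
\begin{proof}
Add a flag to each state. The flag is initially down, and $f$ ignores it. The new letter $-$ applies $M_-$ to states with the flag down, applies $M_+$ to states with the flag up, and leaves the flag down. The new letter $+$ raises the flag if it is down, and otherwise moves to $x_0$ with the flag down. Up to the flag, the vectors reachable from $x_0$ are unchanged. Reading $-,+,+$ sends every vector to $x_0$.
\end{proof}

\subsubsection*{The Mertens--Zamir equations}

Let $u(p,q)$ be the value of the matrix game $\sum_{k,l}p^kq^lG^{kl}$. Write $\cav_p$ for the concave envelope in $p$ and $\vex_q$ for the convex envelope in $q$.

\begin{thm}[\cite{MZ71}; for Definition \ref{def:two} see \cite{Lar,KLRT}]
The value $v$ is the unique continuous solution of
\[
v=\cav_p\min\{u,v\},\qquad v=\vex_q\max\{u,v\}.
\]
\end{thm}

We use three immediate consequences; the third also uses Carath\'eodory's theorem.
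\begin{itemize}
\item[(V1)] $v$ is concave in $p$ and convex in $q$.
\item[(V2)] An affine function of $p$ that lies above $u(\cdot,q)$ lies above $v(\cdot,q)$. An affine function of $q$ that lies below $\max\{u,v\}(p,\cdot)$ lies below $v(p,\cdot)$.
\item[(V3)] For every $(p,q)$ there is a convex combination $p=\sum_j\pi_jp_j$ of $|K|+1$ beliefs with $v(p,q)=\sum_j\pi_j\min\{u,v\}(p_j,q)$.
\end{itemize}

\subsubsection*{Conversations}

\begin{defn}[bi-martingale \cite{AH86}]
A \emph{conversation} is a finitely branching, possibly infinite, rooted tree with positive transition probabilities. Its nodes carry labels $(p,a)$ from a bounded subset of a product of two Euclidean spaces. The label of each internal node is the average of its children's labels. Moreover, either all the children have the node's $a$ (a \emph{signal}), or all have its $p$ (a \emph{lottery}).
\end{defn}

A path that reaches a leaf stays there. The labels along a random path converge almost surely. The conversation \emph{ends in} a set if the limit almost surely belongs to it; then the subtree at any node ends in that set too. To \emph{stop} a conversation at some nodes is to make them leaves.

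\begin{lem}\label{lem:product}
Consider any conversation.
\begin{enumerate}
\item A function that is affine in $p$ and affine in $a$ is a martingale along the random path.
\item Let $F$ and $G$ be nonnegative continuous convex functions. If $F(p)G(a)=0$ almost surely in the limit, then $F(p)G(a)=0$ at every node.
\end{enumerate}
\end{lem}
\begin{proof}
Each step changes only one argument. This gives the first claim, and shows that $FG$ is a bounded nonnegative submartingale.
\end{proof}

In \textsc{Cheap-Talk Signaling}, let $U^k(y)$ be the payoff of type $k$ when Alice plays the mixed action $y$. Let $\Gamma$ be the set of pairs $(p,a)$ for which Alice has a best response $y$ to the belief $p$ such that
\[
a^k\ge U^k(y)\ \text{ for every $k$, with equality whenever } p^k>0 .
\]

\begin{thm}[\cite{AH03}]\label{thm:ah}
Let the prior $p$ have full support. There is an equilibrium in which each type $k$ has expected payoff $a^k$ if and only if some conversation with root $(p,a)$ ends in $\Gamma$.
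\end{thm}

Aumann and Hart also track Alice's payoff. That coordinate imposes no constraint, so we omit it.

\section{Two signalers}

We prove Theorem \ref{thm:two} by turning an automaton into a game whose value is nonnegative exactly when $x_0$ is safe.

\subsubsection*{Construction overview}

Sam's belief stores a vector in one of four blocks, indexed by a \emph{phase} $i\in\{0,1\}$ and a letter. Sue's belief is a number $q\in[-2,2]$. Phase $0$ is costly for Sam when $q>1$, and phase $1$ is costly when $q<-1$. He can escape by a signal that changes the phase and applies a random letter, provided that the vector stays in $C$. Sue can move the clock back and forth at arbitrarily small cost, so Sam breaks even only if he can escape forever.

\subsubsection*{Formal construction}

\paragraph{Regions}
Let $V=(\R^d)^4$, with blocks indexed by $(i,\sigma)\in\{0,1\}\times\{-,+\}$. Let $e_{i\sigma}(x)$ be the vector that has $x$ in block $(i,\sigma)$ and zeros elsewhere. Let $m_i(z)$ be the sum of the coordinates of $z$ in the two blocks of phase $i$. Define
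\[
s_{i\sigma}(x)=2e_{i\sigma}(x)-\tfrac12\sum_{\tau\in\{-,+\}}e_{1-i,\tau}(M_\tau x),
\]
so that
\begin{equation}\label{eq:split}
e_{i\sigma}(x)=\tfrac12s_{i\sigma}(x)+\tfrac14\sum_\tau e_{1-i,\tau}(M_\tau x).
\end{equation}
The eight \emph{regions} are the polytopes $X_{i\sigma}=e_{i\sigma}(C)$ and $S_{i\sigma}=s_{i\sigma}(C)$.

\paragraph{States of nature}
Sam's types are the $4d+1$ vertices of a rational simplex $Z\subset V$ that contains all the regions in its interior. We identify a belief with its barycenter $z\in Z$. Sue's types are $-2$ and $2$, and we identify a belief with its mean $q$. The priors are $z_0=e_{0+}(x_0)$ and $q=0$.

\paragraph{Payoffs}
Put $\ell_0(q)=q-1$ and $\ell_1(q)=-q-1$. Their roots are $t_0=1$ and $t_1=-1$, and $\ell_0+\ell_1=-2$. Define
\[
g_{X_{i\sigma}}(q)=\min\{0,-\ell_i(q)\},\qquad g_{S_{i\sigma}}(q)=\ell_i(q).
\]
We construct a game with
\begin{equation}\label{eq:u}
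u(z,q)=\max_{R}\ \bigl[g_R(q)-3\dist(z,R)\bigr],
\end{equation}
where $R$ ranges over the regions.

The bracket in \eqref{eq:u} equals $\min_j h_{Rj}(z,q)$ for computable rational affine functions $h_{Rj}$, whose number is bounded in terms of $d$. Alice's action is a region $R$, and Bob's action is a function $R\mapsto j(R)$. Alice receives $h_{R,j(R)}$ evaluated at the two types. Under beliefs $(z,q)$ her expected payoff is $h_{R,j(R)}(z,q)$. Choosing a minimizing $j(R)$ for every $R$ is dominant for Bob, so the value is \eqref{eq:u}.

Since $u\ge\ell_i$ on $S_{i\sigma}$, (V2) gives
\begin{equation}\label{eq:side}
v(z,q)\ge\ell_i(q)\qquad\text{for all } z\in S_{i\sigma}\text{ and all } q.
\end{equation}

\subsubsection*{Completeness}

\begin{lem}
If $x_0$ is safe, then $v(z_0,0)\ge0$.
\end{lem}
\begin{proof}
The safe vectors form a compact subset of $C$ that both matrices map into itself. Let $\mu$ be the minimum of $v(e_{i\sigma}(x),q)$ over all safe $x$, all blocks and all $q$. Suppose that $\mu<0$, and fix $z=e_{i\sigma}(x)$ with $x$ safe.

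If $\ell_i(q)\le0$, then $u(z,q)\ge0$. If $\ell_i(q)\ge0$, then \eqref{eq:split}, \eqref{eq:side} and concavity give $v(z,q)\ge\mu/2$. Thus $\max\{u,v\}(z,\cdot)\ge\mu/2$, and (V2) gives $v(z,\cdot)\ge\mu/2>\mu$. This contradicts the definition of $\mu$.
\end{proof}

\subsubsection*{Soundness}

We first bound what Sam can earn while his phase is not costly.

\begin{lem}\label{lem:upper}
If $\ell_i(q)=-\beta\le0$, then $u(z,q)$ and $v(z,q)$ are at most $\beta\,m_{1-i}(z)$ for every $z\in Z$.
\end{lem}
\begin{proof}
On $X_{i\sigma}$, $X_{1-i,\sigma}$, $S_{i\sigma}$ and $S_{1-i,\sigma}$, the function $\beta m_{1-i}$ takes the values $0,\beta,-\beta,2\beta$, respectively. The corresponding values of $g_R(q)$ are $0$, at most $0$, $-\beta$ and $\beta-2$. So $g_R(q)\le\beta m_{1-i}$ on every region $R$. Since $\beta\le3$, the function $\beta m_{1-i}$ is $3$-Lipschitz, and it therefore lies above \eqref{eq:u}. Apply (V2).
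\end{proof}

\begin{lem}\label{lem:spread}
Let $z\in X_{i\sigma}$. If $v(z,q)\ge0$ for one $q\in[-1,1]$, then $v(z,q')\ge0$ for every $q'$.
\end{lem}
\begin{proof}
By symmetry take $i=0$. Lemma \ref{lem:upper} gives $v(z,-2)\le0\le v(z,q)$. By convexity, $v(z,q')\ge0$ for $q'\ge1$. For $q'\le1$ we have $u(z,q')\ge0$. Apply (V2).
\end{proof}

Let $D_{i\sigma}$ be the set of $x\in C$ such that $v(e_{i\sigma}(x),q)\ge0$ for every $q$. It is compact and convex. The next lemma says that Sam is forced to run the automaton.

\begin{lem}\label{lem:step}
If $x\in D_{i\sigma}$, then $M_\tau x\in D_{1-i,\tau}$ for both letters $\tau$.
\end{lem}
\begin{proof}
By convexity it suffices to treat an extreme point $x$ of $D_{i\sigma}$. Put $z=e_{i\sigma}(x)$. For $\eta\in(0,1)$, let $q_\eta$ satisfy $\ell_i(q_\eta)=\eta$. By (V3) there is a convex combination $z=\sum_j\pi_jz_j$ with
\begin{equation}\label{eq:decomp}
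\sum_j\pi_j\min\{u,v\}(z_j,q_\eta)\ge0 .
\end{equation}
Let $R_j$ be a region attaining the maximum in $u(z_j,q_\eta)$. Write $w(X_i)$ for the total weight of the indices with $R_j\in\{X_{i-},X_{i+}\}$, and define $w(S_i)$ and $w(S_{1-i})$ in the same way. Then \eqref{eq:decomp} implies
\[
\eta\bigl(w(S_i)-w(X_i)\bigr)\ \ge\ (2+\eta)\,w(S_{1-i})+3\sum_j\pi_j\dist(z_j,R_j).
\]
In particular $w(S_i)\ge w(X_i)$, and the right side is at most $\eta$.

Let $\eta\to0$ along a sequence on which the $R_j$ are constant and the $\pi_j,z_j$ converge. Discard terms whose limiting weight is zero. In the limit, $z_j\in R_j$ for every $j$, $w(S_{1-i})=0$, and $w(S_i)\ge w(X_i)$. Also \eqref{eq:decomp} holds with $t_i$ in place of $q_\eta$. Lemma \ref{lem:upper} gives $u(\cdot,t_i)\le0$, so $v(z_j,t_i)\ge0$ for every $j$.

All the remaining regions are nonnegative in the two blocks of phase $i$, and $z$ vanishes in one of these blocks. So the only regions that can occur are $X_{i\sigma}$, $S_{i\sigma}$ and the two regions $X_{1-i,\tau}$. Averaging within each region, we obtain
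\[
e_{i\sigma}(x)=\alpha\,e_{i\sigma}(x')+\gamma\,s_{i\sigma}(x'')+\sum_\tau\lambda_\tau\,e_{1-i,\tau}(y_\tau),\qquad\gamma\ge\alpha,
\]
with $x',x'',y_\tau\in C$. By concavity and Lemma \ref{lem:spread}, we have $x'\in D_{i\sigma}$ if $\alpha>0$, and $y_\tau\in D_{1-i,\tau}$ if $\lambda_\tau>0$. Comparing blocks gives
\[
x=\alpha x'+2\gamma x'',\qquad \lambda_\tau y_\tau=\tfrac\gamma2M_\tau x''.
\]
Summing coordinates gives $\alpha+2\gamma=1$ and $\lambda_\tau=\gamma/2$. Hence $\gamma\ge1/3$ and $M_\tau x''=y_\tau\in D_{1-i,\tau}$.

Now \eqref{eq:split}, \eqref{eq:side} and concavity give $v(e_{i\sigma}(x''),t_i)\ge0$. So $x''\in D_{i\sigma}$ by Lemma \ref{lem:spread}. Since $x$ is extreme, $x''=x$.
\end{proof}

If $v(z_0,0)\ge0$, then $x_0\in D_{0+}$ by Lemma \ref{lem:spread}. By Lemma \ref{lem:step}, every vector reachable from $x_0$ lies in some $D_{i\sigma}\subseteq C$, so $x_0$ is safe. Together with completeness and Theorem \ref{thm:pfa}, this proves Theorem \ref{thm:two}.

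\section{Cheap talk is even harder}

We now prove Theorem \ref{thm:talk}. Throughout this section the automaton satisfies the promise of Lemma \ref{lem:reset}. We identify the letters $-,+$ with the numbers $-1,+1$.

\subsubsection*{Construction overview}

We first build a set of terminal labels such that conversations ending in it must run the automaton. The second coordinate of a label is again a clock $q\in[-2,2]$. A lottery moves the clock to the left or to the right, and its direction selects the next letter.

We then realize this set in a game. Alice has one action for each terminal region, and at other beliefs she turns to \emph{junk} actions, which are worthless to Sam. A special type $\star$ can be paid only after a signal that promises all the other types their full payoff. Such a promise leaves no room for junk.

\subsection{A conversation that runs an automaton}

Let $V=(\R^d)^3$, with blocks indexed by $0,-,+$. Let $e_0,e_-,e_+$ be the block embeddings, and let $m_0,m_-,m_+$ be the sums of the coordinates in each block. For $\sigma=\pm1$, define the following regions, each with a clock value $q_R$:
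\[
\begin{array}{l|c|c}
\text{region } R & q_R & (m_0,m_\sigma,m_{-\sigma})\\ \hline
Y_\sigma=e_\sigma(\Delta_d) & 2\sigma & (0,1,0)\\
S_\sigma=\{2e_0(x)-e_\sigma(M_\sigma x):x\in C\} & \sigma & (2,-1,0)\\
T_\sigma=\{2e_\sigma(y)-e_0(y):y\in\Delta_d\} & 0 & (-1,2,0)
\end{array}
\]
The pairs $(m_-,m_+)$ of the six regions are distinct, so the regions are disjoint. Let $W=\bigcup_R R\times\{q_R\}$. Let $W^*$ be the set of roots $(z,q)$ of conversations that end in $W$.

\begin{lem}\label{lem:yes}
If $x_0$ is safe, then $(e_0(x_0),\tfrac12)\in W^*$.
\end{lem}
\begin{proof}
From $(e_0(x),q)$ with $x$ safe and $|q|<1$, hold a lottery between the clocks $-1$ and $+1$. At clock $\sigma$, put $y=M_\sigma x$ and take three steps, each with two equally likely outcomes:
\begin{enumerate}
\item Signal $2e_0(x)-e_\sigma(y)\in S_\sigma$ and stop, or signal $e_\sigma(y)$.
\item Move the clock to $2\sigma$ and stop, or move it to $0$.
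\item Signal $2e_\sigma(y)-e_0(y)\in T_\sigma$ and stop, or signal $e_0(y)$.
\end{enumerate}
With probability $7/8$ we stop in $W$. Otherwise we are at $(e_0(y),0)$ with $y$ safe, and we repeat.
\end{proof}

\begin{lem}\label{lem:no}
If no vector is safe, then $W^*$ contains no point with clock $\frac12$.
\end{lem}
\begin{proof}
Apply Lemma \ref{lem:product} with $F$ the distance to a convex set and $G$ equal to $(\sigma q-1)_+$ or $(\sigma q)_+$. For every $(z,q)\in W^*$ we get:
\begin{itemize}
\item[(a)] if $\sigma q>1$, then $z\in Y_\sigma$;
\item[(b)] if $\sigma q>0$, then $z\in\conv(S_\sigma\cup Y_\sigma)$.
\end{itemize}
In case (b), block $-\sigma$ of $z$ vanishes, and $m_0(z)\ge0$ with equality only if $z\in Y_\sigma$. If block $\sigma$ also vanishes, then $z\in e_0(C)$.

Hence any $z$ that occurs in $W^*$ with both a positive and a negative clock is $e_0(x)$ for some $x\in C$. Let $E_0$ be the set of these vectors $x$, and let $E\subseteq C$ be its closed convex hull. We show that both matrices map $E$ into itself. In each step below we stop a conversation that witnesses the given point of $W^*$.

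\emph{Step 1: if $(e_\sigma(y),0)\in W^*$, then $y\in E$.}
Stop at the first node whose children do not all have clock $0$. Such a node has children with clocks of both signs, so its first coordinate lies in $e_0(E)$. Paths that are never stopped end in $T_-\cup T_+$. Thus $e_\sigma(y)\in\conv(T_-\cup T_+\cup e_0(E))$. Block $-\sigma$ shows that $T_{-\sigma}$ has weight zero. Block $\sigma$ shows that $T_\sigma$ contributes the point $2e_\sigma(y)-e_0(y)$ with weight $1/2$. The other half is then $e_0(y)$, so $y\in E$.

\emph{Step 2: if $(e_\sigma(y),q)\in W^*$ and $\sigma q<2$, then $y\in E$.}
By (b), $\sigma q\ge0$, and Step 1 covers $q=0$. Otherwise, stop at the first node that has a child with $\sigma q\le0$. Every node of the stopped conversation has $\sigma q>0$, and hence $m_0\ge0$. The martingale $m_0$ starts at zero, so it stays there. Thus $z\in Y_\sigma$ at every node.

A stopping node holds a lottery, so its $z$ also occurs with a clock satisfying $\sigma q\le0$. That clock is $0$ by (b), and Step 1 gives $z\in e_\sigma(E)$. Paths that are never stopped end in $Y_\sigma$, at clock $2\sigma$. So $(2-\sigma q)_+\dist(z,e_\sigma(E))$ vanishes in the limit. By Lemma \ref{lem:product} it vanishes at the root.

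\emph{Step 3: if $(z,q)\in W^*$ and $0<\sigma q\le1$, then $z\in\conv(S_\sigma\cup e_\sigma(E))$.}
Stop at the first node that has a child with $\sigma q>1$. This node holds a lottery, so its first coordinate lies in $Y_\sigma$ by (a). Its own clock has $\sigma q\le1$, so its first coordinate lies in $e_\sigma(E)$ by Step 2. Paths that are never stopped end in $S_\sigma$ or with $\sigma q\le0$. Apply Lemma \ref{lem:product} to $(\sigma q)_+\dist(z,\conv(S_\sigma\cup e_\sigma(E)))$.

Now take $x\in E_0$ and either letter $\sigma$. By (a) and Step 3, $e_0(x)$ is a convex combination of some $2e_0(x')-e_\sigma(M_\sigma x')$ and some $e_\sigma(y)$ with $y\in E$. Comparing blocks, the weights are $1/2$, $x'=x$, and $M_\sigma x=y$. Hence $M_\sigma E\subseteq E\subseteq C$. Every vector of $E$ is therefore safe, so $E$ is empty.

Finally, suppose that $(z,\frac12)\in W^*$. Step 3 gives $z\in S_+$, so $m_+(z)=-1$. But $(1-q)_+(-m_+(z))_+$ vanishes on $W$, and hence on $W^*$. This is a contradiction.
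\end{proof}

\subsection{The game}

\subsubsection*{Formal construction}

\paragraph{States of nature}
Fix a rational simplex $Z\subset V$ that contains the six regions in its interior. Sam's types are the vertices of $Z$ and three more types, $\uparrow$, $\downarrow$ and $\star$. For a belief $p$, write $r=p^\star$.

For $z\in Z$, let $P(z)$ be the belief that gives probability $0$ to $\star$, gives $1/4$ to each of $\uparrow$ and $\downarrow$, and gives each vertex half of its barycentric coordinate in $z$. The map $P$ is affine and injective. The prior is
\[
p_0=r_0\mathbf 1_\star+(1-r_0)P(e_0(x_0)),\qquad r_0=\epsilon/2,
\]
where $\mathbf 1_\star$ is the point mass on $\star$. It has full support.

\paragraph{Alice's payoffs}
We specify each action by its expected payoff, which is an affine function of the belief. Choose an affine map $c$ on beliefs with $c(P(z))=(m_-(z),m_+(z))$. It has a constant value $c_R\in\mathbb Z^2$ on $P(R)$, and these six values are distinct. Alice has the following actions.
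\begin{itemize}
\item For each region $R$, a \emph{region action} with payoff $b_R(p)=2\langle c_R,c(p)\rangle-\|c_R\|_2^2$.
\item Describe each polytope $P(R)$ by affine inequalities $h\le0$, scaled so that $|h|\le1/2$ on all beliefs. For each such inequality there is a \emph{junk action} with payoff $b_R+h$.
\item Let $\Lambda>0$ be a rational bound on the absolute values of all the payoffs above. There is one more junk action, with payoff $\Lambda(8r-2)$.
\item Two \emph{gate actions}: $G_1$ with payoff $\Lambda(8r-2)+(r-\frac12)$, and $G_2$ with that payoff plus $r-\frac23$.
\end{itemize}

On $P(R)$ we have $b_R-b_{R'}=\|c_R-c_{R'}\|_2^2\ge1$ for $R'\ne R$. There $r=0$, so the last three actions pay at most $-2\Lambda$. Off $P(R)$, some $b_R+h$ exceeds $b_R$. For $r\ge1/2$, the last junk action pays at least $2\Lambda$. Therefore:
\begin{itemize}
\item[(B1)] The action of region $R$ is a best response exactly on $P(R)$.
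\item[(B2)] If $r<1/2$, no gate action is a best response. If $r>1/2$, only gate actions are.
\item[(B3)] $G_2$ is a best response exactly when $r\ge2/3$.
\end{itemize}

\paragraph{Sam's payoffs}
Let $\delta=\epsilon/3$. Sam's payoffs are
\[
\begin{array}{l|cccc}
 & \star & \uparrow & \downarrow & \text{vertices of } Z\\ \hline
\text{region } R & 1 & 1+\delta(q_R-\frac12) & 1-\delta(q_R-\frac12) & 1\\
G_2 & 1&1&1&1\\
G_1 & 0&1&1&1\\
\text{junk} & 0&0&0&0
\end{array}
\]
They lie in $[0,1+\epsilon]$. We analyze these payoffs and rescale at the end. The numbers of types and actions are bounded in terms of $d$.

\subsubsection*{Completeness}

\begin{lem}\label{lem:talk-yes}
If $x_0$ is safe, some equilibrium gives every type expected payoff $1$.
\end{lem}
\begin{proof}
Let $a(q)$ be the payoff vector that gives $1+\delta(q-\frac12)$ to $\uparrow$, gives $1-\delta(q-\frac12)$ to $\downarrow$, and gives $1$ to all other types. Start at $(p_0,a(\frac12))$, and split the belief into $\mathbf 1_\star$ and $P(e_0(x_0))$. The first child lies in $\Gamma$, using $G_2$. At the second child, attach the image of the conversation of Lemma \ref{lem:yes} under $(z,q)\mapsto(P(z),a(q))$. It ends in $\Gamma$ by (B1). Apply Theorem \ref{thm:ah}.
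\end{proof}

\subsubsection*{Soundness}

Assume from now on that no vector is safe. Call a payoff vector $a$ \emph{full} if $a^k\ge1$ for every $k\ne\star$.

\begin{lem}\label{lem:full}
No conversation that ends in $\Gamma$ has a node with $r<1/2$ and a full payoff vector.
\end{lem}
\begin{proof}
Suppose otherwise, and take that node as the root. We will remove the junk and the gate actions from this conversation, and then contradict Lemma \ref{lem:no}.

Consider
\[
\Phi(p,a)=\sum_{k\ne\star}p^k(1-a^k).
\]
At a point of $\Gamma$, this is $1-r$ times the probability that Alice plays junk. Indeed, gate actions contribute zero, and so do region actions, because $p^\uparrow=p^\downarrow$ on $P(R)$. By Lemma \ref{lem:product}, $\Phi$ is a martingale. It is nonpositive at the root and nonnegative in the limit, so its limit is zero almost surely. Junk is not a best response when $r=1$, so Alice almost surely plays no junk. By (B1) and (B2), the limit is then of one of two kinds:
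\begin{itemize}
\item[(i)] $p\in P(R)$ for a region $R$, and $a^k$ is the payoff of the action $R$ for every $k\ne\star$;
\item[(ii)] $r\ge1/2$ and $a$ is full.
\end{itemize}
In (i) we used that every type other than $\star$ has positive probability on $P(R)$.

Next put $\Psi(a)=\sum_{k\ne\star}(a^k-1)$. It is zero in case (i) and nonnegative in case (ii). The product $(\frac12-r)_+\Psi(a)_+$ vanishes in both cases, so $\Psi\le0$ at the root. Since $\Psi$ is a martingale, its limit is zero almost surely. Thus $a^k=1$ for all $k\ne\star$, both at the root and in case (ii).

Define the clock of a node by $q=\frac12+(a^\uparrow-1)/\delta$. It equals $\frac12$ at the root and in case (ii). In case (i) it equals $q_R\ne\frac12$. The product $r\,|q-\frac12|$ vanishes in both cases, and hence at every node.

Since $r<1/2$ at the root, case (i) has positive probability. So some node with clock $\frac12$ has a child with a different clock. That child has $r=0$, and so does the node, because the step is a lottery. In the subtree of this node, $r$ is always zero and the limit is of kind (i). All beliefs in the subtree are averages of limit beliefs, so they lie in $P(Z)$. Relabeling each node by $(P^{-1}(p),q)$ gives a conversation that starts at clock $\frac12$ and ends in $W$. This contradicts Lemma \ref{lem:no}.
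\end{proof}

\begin{lem}\label{lem:talk-no}
Every equilibrium gives Sam expected payoff at most $\epsilon$.
\end{lem}
\begin{proof}
Take a conversation with root $(p_0,a_0)$ that ends in $\Gamma$. By (B2), the product $(r-\frac12)_+(1-a^k)_+$ vanishes on $\Gamma$ for every $k\ne\star$. So every node with $r>1/2$ has a full payoff vector.

Suppose that such a node exists, and take the first one on its path. Its parent has $r\le1/2$, so the step to it is a signal. It therefore has a sibling with $r<1/2$ and the same payoff vector, contrary to Lemma \ref{lem:full}. Hence $r\le1/2$ at every node and in the limit.

If $0<r\le1/2$, Alice's best responses are junk or $G_1$, and these pay $\star$ nothing. So $r\,a^\star=0$ in the limit. This product is a martingale and $r_0>0$, so $a_0^\star=0$. Since $a^\star\ge0$ on $\Gamma$, the limit of $a^\star$ is zero almost surely. Region actions pay $\star$ one, so Alice almost surely plays none of them.

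Only junk and gate actions remain, and gate actions require $r\ge1/2$. Thus $p\cdot a\le2r$ in the limit. Both sides are martingales, so $p_0\cdot a_0\le2r_0=\epsilon$. Apply Theorem \ref{thm:ah}.
\end{proof}

Divide Sam's payoffs by $1+\epsilon$, so that they lie in $[0,1]$. If $x_0$ is safe, Lemma \ref{lem:talk-yes} gives an equilibrium worth $1/(1+\epsilon)\ge1-\epsilon$ to Sam. Otherwise no vector is safe, and Lemma \ref{lem:talk-no} bounds every equilibrium by $\epsilon$. By Lemma \ref{lem:reset}, this proves Theorem \ref{thm:talk}.

\begin{thebibliography}{99}\small
\bibitem{AH86} R.~J. Aumann and S.~Hart. Bi-convexity and bi-martingales. \emph{Israel Journal of Mathematics} 54, 1986.
\bibitem{AH03} R.~J. Aumann and S.~Hart. Long cheap talk. \emph{Econometrica} 71, 2003.
\bibitem{AM} R.~J. Aumann and M.~Maschler. \emph{Repeated Games with Incomplete Information}. MIT Press, 1995.
\bibitem{BTXZ} Y.~Babichenko, I.~Talgam-Cohen, H.~Xu and K.~Zabarnyi. Algorithmic cheap talk. In \emph{EC}, 2024.
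\bibitem{BC} V.~D. Blondel and V.~Canterini. Undecidable problems for probabilistic automata of fixed dimension. \emph{Theory of Computing Systems} 36, 2003.
\bibitem{CCD} Y.~Cheng, H.~Y. Cheung, S.~Dughmi, E.~Emamjomeh-Zadeh, L.~Han and S.-H. Teng. Mixture selection, mechanism design, and signaling. In \emph{FOCS}, 2015.
\bibitem{CS} V.~P. Crawford and J.~Sobel. Strategic information transmission. \emph{Econometrica} 50, 1982.
\bibitem{Dug} S.~Dughmi. On the hardness of signaling. In \emph{FOCS}, 2014.
\bibitem{For} F.~Forges. Equilibria with communication in a job market example. \emph{Quarterly Journal of Economics} 105, 1990.
\bibitem{Hart} S.~Hart. Nonzero-sum two-person repeated games with incomplete information. \emph{Mathematics of Operations Research} 10, 1985.
\bibitem{KLRT} F.~Koessler, M.~Laclau, J.~Renault and T.~Tomala. Long information design. \emph{Theoretical Economics} 17, 2022.
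\bibitem{Lar} R.~Laraki. The splitting game and applications. \emph{International Journal of Game Theory} 30, 2001.
\bibitem{MHC} O.~Madani, S.~Hanks and A.~Condon. On the undecidability of probabilistic planning and related stochastic optimization problems. \emph{Artificial Intelligence} 147, 2003.
\bibitem{MSZ} J.-F. Mertens, S.~Sorin and S.~Zamir. \emph{Repeated Games}. Cambridge University Press, 2015.
\bibitem{MZ71} J.-F. Mertens and S.~Zamir. The value of two-person zero-sum repeated games with lack of information on both sides. \emph{International Journal of Game Theory} 1, 1971.
\bibitem{MZ81} J.-F. Mertens and S.~Zamir. Incomplete information games with transcendental values. \emph{Mathematics of Operations Research} 6, 1981.
\bibitem{Paz} A.~Paz. \emph{Introduction to Probabilistic Automata}. Academic Press, 1971.
\bibitem{Rub} A.~Rubinstein. Honest signaling in zero-sum games is hard, and lying is even harder. In \emph{ICALP}, 2017. arXiv:1510.04991.
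\end{thebibliography}

\end{document}
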